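\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{Positive cones of skew fields finitely generated as semirings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 12K10, 16K40, 16W80; Secondary 06F15, 16S85, 16Y60}
\keywords{Parasemifield, semiring, ordered skew field, finitely generated, free skew field, deformation}

\begin{abstract}
The positive cone of an ordered skew field is a parasemifield, i.e., a semiring whose multiplicative semigroup is a group. Commutative parasemifields which are finitely generated as semirings are additively idempotent, and they are classified by finite rooted forests. We show that without commutativity even the positive cone of an ordered skew field can be finitely generated, and by multiplication alone: for every countable ordered field $k$ there is an ordered skew field with centre $k$ whose positive cone is generated by four elements as a group (Theorem \ref{main}).

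In particular, there are continuum many finitely generated additively cancellative parasemifields. The proof combines an invariant ordering of free skew fields with a deformation of an infinite presentation of a skew field.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

A parasemifield is a semiring in which multiplication is a group operation. There are two classical sources of examples. Every lattice-ordered group is a parasemifield with the idempotent addition $x+y=x\vee y$. At the other extreme, the positive cone $D^+$ of an ordered field or skew field $D$ is a parasemifield whose addition is cancellative. (Definitions are collected in Section \ref{sec:2}. Addition is always commutative in this paper, but multiplication need not be.)

El Bashir, Hurt, Jan\v ca\v r\'\i k and Kepka \cite{BHJK} reduced the study of ideal-simple commutative semirings to that of commutative parasemifields, and those which are finitely generated as semirings are by now completely understood. Building on work of Busaniche, Cabrer and Mundici \cite{BCM}, Kala \cite{K} showed that the additively idempotent ones are the lattice-ordered groups attached to finite rooted forests. It had been conjectured that there are no others. This was proved by Je\v zek, Kala and Kepka \cite{JKK} for two generators, and then in general by Kala and Korbel\'a\v r:

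\begin{theorem}[\cite{KK}]\label{KK}
A commutative parasemifield which is finitely generated as a semiring is additively idempotent. A finitely generated ideal-simple commutative semiring which is not a ring is additively idempotent or additively constant.
\end{theorem}

The non-commutative case is among the open directions named in \cite{K}. If one only wants to defeat idempotency, it suffices to take a finitely generated central extension of an ordered group by $\mathbb Q^+$ (such groups go back to Hall \cite{Hall}) and to let $x+y$ be the dominant summand unless $x$ and $y$ are proportional. But this addition is still essentially tropical. The real question is whether finite generation is compatible with an addition that cancels.

We show that it is, in the strongest form. Our Theorem \ref{main} gives, \emph{for every countable ordered field $k$, an ordered skew field $D$ with centre $k$ such that the group $D^+$ is generated by four elements}. Thus $D^+$ is a finitely generated semiring, and addition is not even needed to generate it. The group $D^+$ is moreover a product of finitely many cyclic subgroups, and it can be made to contain any countable ordered group. Both assertions of Theorem \ref{KK} therefore fail without commutativity, and the countable list of \cite{K} is joined by continuum many cancellative examples (Corollary \ref{cor}).

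\

Finite generation of skew fields is an old subject; see Goodearl and Letzter \cite{GL} for its history and for many negative results. Counterexamples to the Kurosh problem were recently announced in \cite{OAI} and \cite{Kh}. They are finitely generated as algebras over their centres, but they are algebraic, and so by a theorem of Albert \cite{Al} they cannot be ordered. Our skew fields are in particular finitely generated as rings. We claim no priority for such unordered consequences: our subject is the positive cone, where subtraction is not available.

The ordering is a substantial constraint. The usual tool for finite generation is to conjugate old elements into a prescribed position, as in \cite{HNN}, and such extensions need not be orderable. Furthermore, if $D^+$ is finitely generated, then the natural valuation of $D$ has a non-trivial real-valued coarsening $v$. Conjugation does not change $v$, and so it cannot move the elements $1+h$ with $v(h)>0$ into a skew subfield on which $v$ is trivial. If we adjoin a new infinitesimal in order to generate these elements, we only create new ones of the same kind.

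We break this circle in two stages. First we construct an ordered skew field $K$ with an action of $\Z^2$ such that $K^+$ is generated by two orbits, and we find an explicit presentation of $K$. Then we deform the skew group ring $K*\Z^2$. Infinitely many of its defining relations say that a certain commutator equals $1$, and they turn out to be so independent that these commutators can be set equal to all the elements $1+h$ at once.

Several ideas are borrowed. Encoding countably many elements by words in a few generators goes back to \cite{HNN}. Theorem \ref{free} is an analogue, for a class of skew fields, of the functorial orderings of free products of groups due to Bergman \cite{Be} and Rolfsen \cite{Ro}. Its proof is a variant of the specialization arguments of Amitsur \cite{Am} and Cohn \cite{C}; for earlier work on ordering skew fields of fractions see R\'ev\'esz \cite{Re}. The last stage follows the principle, familiar from Gerstenhaber \cite{Ge}, that deformations are unobstructed in cohomological dimension two.

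\

Section \ref{sec:2} recalls the results on skew fields that we use. In Section \ref{sec:3} we order free skew fields in an invariant way. Section \ref{sec:4} constructs $K$ and its presentation, and in Section \ref{sec:5} we prove the main theorem.

\section{Skew fields and localizations}\label{sec:2}

A \emph{semiring} is a non-empty set with an associative and commutative addition and an associative multiplication which distributes over it from both sides. It is a \emph{parasemifield} if it is a group under multiplication. An \emph{ordered skew field} is a skew field $D$ with a subset $D^+$, closed under addition and multiplication, such that $D$ is the disjoint union of $D^+$, $\{0\}$ and $-D^+$. An \emph{ordered group} is a group with a total order invariant on both sides. We write $[x,y]=xyx^{-1}y^{-1}$.

We fix a countable ordered field $k$. All rings are $k$-algebras with $1$, all homomorphisms and derivations are $k$-linear, and $\otimes$ means $\otimes_k$.

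Let an ordered group $P$ act on an ordered skew field $C$ by order-preserving automorphisms. The skew group ring $C*P$ lies in the \emph{Mal'cev--Neumann skew field} $C((P))$ of series $\sum c_pp$ with well-ordered support \cite{N}. We order $C((P))$ by the sign of the coefficient at the least element of the support. The skew subfield generated by $C*P$ is denoted by $C(P)$.

Let $\pi:R\to K$ be a homomorphism to a skew field which is generated, as a skew field, by $\pi(R)$. Let $R_\pi$ be obtained from $R$ by universally inverting all square matrices whose images over $K$ are invertible. It is generated by the image of $R$ and the entries of these inverses, and a homomorphism from $R_\pi$ is determined by its values on $R$.

\begin{theorem}[\cite{C}, Chapter 4]\label{local}
The ring $R_\pi$ is local, with residue skew field $K$.
\end{theorem}

We say that $K$ is a \emph{universal localization} of $R$ if $R_\pi=K$. A square matrix over a local ring is invertible as soon as its residue is. This gives the following lemma; for b), use the local ring $K\oplus N$ with $N^2=0$.

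\begin{lemma}\label{lift}
a) Let $K$ be a universal localization of $R$, and let $\Lambda$ be a local ring whose residue skew field contains $K$. Every homomorphism $R\to\Lambda$ lifting $\pi$ extends to a homomorphism $K\to\Lambda$ lifting the inclusion.

b) For any $\pi:R\to K$ as above, every derivation from $R$ to a $K$-bimodule $N$ extends uniquely to $R_\pi$.
\end{lemma}

We need three more classical results. Parts a) and c) are in \cite[Chapters 4 and 5]{C}. Part b) is the theorem of Lewin \cite{L}, in the form for crossed products which follows from \cite{Hu} and \cite{LL}: $C(P)$ is the universal skew field of fractions of the free ideal ring $C*P$.

\begin{theorem}\label{classical}
a) For a skew field $C$, the free product $C*_kk[x]$ embeds in a skew field which is its universal localization, namely the \emph{free skew field} on $x$ over $C$.

b) If the ordered group $P$ is free, then $C(P)$ is a universal localization of $C*P$.

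c) Two skew fields containing a skew field $C$ embed over $C$ in a common skew field.
\end{theorem}

\section{Existence of an invariant ordering}\label{sec:3}

We want to order the free skew field on $x$ over an ordered skew field $C$ so that the substitutions $x\mapsto fx$ with $f\in C^+$ preserve the order. The construction uses commuting copies of $C$. To have these available, we let $C$ come with a rule for extending its scalars.

Let $\mathcal O$ be the category of ordered skew fields containing the ordered field $k$ in their centre, with order-preserving embeddings as morphisms. We usually treat these embeddings as inclusions.

\begin{definition}
A \emph{uniform extension} is a functor $T:\mathcal O\to\mathcal O$ together with a natural embedding $M\subset T(M)$ such that:
\begin{itemize}
\item[(U1)] $M$ and $T(k)$ commute elementwise in $T(M)$ and generate it as a skew field;
\item[(U2)] if $M\subset N$, then elements of $N$ which are right linearly independent over $M$ remain so over $T(M)$ inside $T(N)$.
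\end{itemize}
A \emph{morphism} $T\to T'$ is a natural transformation which is the identity on each $M$.
\end{definition}

By (U1), a morphism is determined by its effect on $T(k)$, and conjugation by a non-zero element of $T(k)$ is an automorphism of $T$. Composites and direct limits of uniform extensions are again uniform extensions. We shall use two further constructions. In both, (U1) is clear and (U2) is checked coefficient by coefficient.

First, let $G$ be an ordered group, acting trivially, and let $k\subset L\subset k((G))$ be a skew subfield. Let $T_L(M)$ be the skew subfield of $M((G))$ generated by $M$ and $L$. Then $T_L$ is a uniform extension with $T_L(k)=L$.

Second, if an ordered group $P$ acts on $T$ by automorphisms, then $M\mapsto T(M)(P)$ is a uniform extension, denoted by $T(P)$. A morphism $T\to T'$ and an order-preserving embedding $P\to P'$, compatible with the actions, induce a morphism $T(P)\to T'(P')$.

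The next lemma provides a wreath product of $T$ with $\Z$.

\begin{lemma}\label{wreath}
To each uniform extension $T$ one can attach a uniform extension $WT$, a morphism $T\subset WT$ and a positive element $\tau\in WT(k)$ with the following properties.

a) If $\theta:T\to T'$ is a morphism and $f\in T'(k)^+$, then $\theta$ extends to a morphism $WT\to WT'$ with $\tau\mapsto f\tau$.

b) Put $C=T(k)$. Then $WT(k)$ lies in a skew Laurent series field $Z((\tau))$ with $C\subset Z$, and for each $d\geq0$ the map
$$C^{\otimes(d+1)}\to Z\tau^d,\qquad c_0\otimes\dots\otimes c_d\mapsto c_0\tau c_1\cdots\tau c_d$$
is injective.
\end{lemma}

\begin{proof}
For a finite set $I\subset\Z$, let $T^I$ be the composite of copies of $T$ indexed by $I$, the least index being innermost. Then $T^I(M)$ is generated by $M$ and by pairwise commuting copies $C^{(i)}$ of $C$, $i\in I$. For $I\subset J$, inserting the natural embeddings gives a morphism $T^I\to T^J$ with $c^{(i)}\mapsto c^{(i)}$. Let $T^{\Z}$ be the direct limit. It has the shift automorphism $c^{(i)}\mapsto c^{(i+1)}$. Moreover, by composing natural transformations, any family of morphisms $\theta_i:T\to T'$ induces a morphism $T^{\Z}\to (T')^{\Z}$ with $c^{(i)}\mapsto\theta_i(c)^{(i)}$.

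Let the infinite cyclic group $\langle\tau\rangle$, ordered by exponents, act by the shift. Put $WT=T^{\Z}(\langle\tau\rangle)$ and embed $T$ as the factor with index $0$.

a) Let $\beta:T^{\Z}\to(T')^{\Z}$ be induced by $\theta_i=\theta$ for $i\geq0$ and $\theta_i(c)=f^{-1}\theta(c)f$ for $i<0$. We have
$$\beta(\tau z\tau^{-1})=(f\tau)\beta(z)(f\tau)^{-1}$$
for $z\in M$ and for $z=c^{(i)}$, hence for all $z\in T^{\Z}(M)$. Since $(f\tau)^n$ is a positive multiple of $\tau^n$, the map $\sum z_n\tau^n\mapsto\sum\beta(z_n)(f\tau)^n$ is an order-preserving embedding of series fields, natural in $M$. It restricts to the required morphism.

b) Take $Z=T^{\Z}(k)$. Then $c_0\tau c_1\cdots\tau c_d=c_0^{(0)}c_1^{(1)}\cdots c_d^{(d)}\tau^d$. By (U2), applied to $k\subset N=T^{\{0,\dots,d-1\}}(k)$, multiplication $N\otimes C^{(d)}\to T(N)$ is injective. The claim follows by induction on $d$.
\end{proof}

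\begin{theorem}\label{free}
To each uniform extension $T$ one can attach a uniform extension $T\langle a\rangle$, a morphism $T\subset T\langle a\rangle$ and a positive element $a\in T\langle a\rangle(k)$ such that:

a) $T\langle a\rangle(k)$ is the free skew field on $a$ over $T(k)$;

b) if $\theta:T\to T'$ is a morphism and $f\in T'(k)^+$, then $\theta$ extends uniquely to a morphism $T\langle a\rangle\to T'\langle a\rangle$ with $a\mapsto fa$, which is an isomorphism if $\theta$ is.
\end{theorem}

\begin{proof}
Put $T_0=T$ and $T_n=WT_{n-1}$, with distinguished element $\tau_n$. Write $C_n=T_n(k)$ and $x_n=\tau_1+\dots+\tau_n\in C_n$, with $x_0=0$. Fix a non-principal ultrafilter on $\mathbb N$, the same for all $T$. Let $T\langle a\rangle(M)$ be the skew subfield of the ultraproduct of the $T_n(M)$ generated by $T(M)$ and $a=(x_n)_n$. Conditions (U1) and (U2) are inherited from the $T_n$.

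b) By Lemma \ref{wreath} a) and induction, $\theta$ extends to morphisms $T_n\to T_n'$ with $\tau_j\mapsto f\tau_j$ for $j\leq n$. They send $x_n$ to $fx_n$ and so induce the required morphism. Uniqueness is clear. If $\theta$ is invertible, the inverse is obtained from $\theta^{-1}$ and the element $\theta^{-1}(f)^{-1}$.

a) Let $U$ be the free skew field on $x$ over $C_0$, and let $A(x)$ be an $N\times N$ matrix over $C_0*_kk[x]$ which is invertible over $U$. Let $r_n$ be the rank of $A(x_n)$ over $C_n$. We claim that $r_{n+1}\geq r_n$, with strict inequality if $r_n<N$.

Write $r=r_n$ and $\tau=\tau_{n+1}$, so that $C_{n+1}\subset Z((\tau))$. Let $Q\subset Z[[\tau]]$ be the ring of series whose term of degree $d$ is a sum of products $c_0\tau c_1\cdots\tau c_d$ with $c_j\in C_n$. It is local, with residue skew field $C_n$. The matrix $A(x_{n+1})=A(x_n+\tau)$ has entries in $Q$ and residue $A(x_n)$. So it has an $r\times r$ submatrix which is invertible over $Q$, and $r_{n+1}\geq r$.

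Suppose that $r_{n+1}=r<N$. Then the Schur complement of this submatrix is zero, so $A(x_n+\tau)$ is the product of an $N\times r$ and an $r\times N$ matrix over $Q$. By Theorem \ref{classical} c), embed $C_n$ and $U$ over $C_0$ in a skew field $V$, and let $z$ be a central indeterminate. By Lemma \ref{wreath} b), $Q$ is the completion of $C_n*_kk[\tau]$ with respect to the degree in $\tau$. Hence there is a homomorphism $Q\to V[[z]]$ which is the identity on $C_n$ and sends $\tau$ to $z(x-x_n)$. It follows that the matrix $A(x_n+z(x-x_n))$ over $V[z]$ is singular over $V((z))$, hence over $V(z)$. But its value at $z=1$ is the invertible matrix $A(x)$. So it is invertible over $V[[z-1]]$, hence over $V(z)$. This contradiction proves the claim.

Thus $A(x_n)$ is invertible for $n\geq N$, and so $A(a)$ is invertible over $T\langle a\rangle(k)$. By Theorem \ref{classical} a), $x\mapsto a$ extends to a homomorphism $U\to T\langle a\rangle(k)$. Its image is a skew subfield containing the generators, so it is an isomorphism.
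\end{proof}

\section{The residue skew field}\label{sec:4}

From now on we fix an ordered group $G$ and a countable skew field $L$ with $k\subset L\subset k((G))$. The reader may think of $L=k$.

Order $\Z^2$ by declaring $(p,q)\succ0$ if $q>0$, or if $q=0$ and $p>0$. Let $F$ be the free group on letters $s_i$, $i\in\Z^2$, and let $F_X=\langle s_i\mid i\in X\rangle$. We give $F$ the Magnus ordering built from $\prec$. It is invariant under translation of the indices.

We shall adjoin elements $s_i$ and $a_i$ to $L$ in increasing order of $i$. For $j\succ i$, conjugation by $s_j$ will multiply $a_i$ by a prescribed element constructed before $a_i$. Since $\prec$ is not a well-ordering, we do this on suitable finite sets of indices and pass to the limit.

\begin{definition}
A \emph{list of rules} is a finite or infinite sequence of triples $(d_n,Y_n,c_n)$ with the following properties. The $d_n$ are increasing positive integers, and $Y_n$ is a finite subset of $\{(p,q)\mid 0<p<d_n,\ q<0\}$. Call $X\subset\Z^2$ \emph{closed} if
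$$i\in X\text{ and }i+(d_n,0)\in X\quad\text{imply}\quad i+Y_n\subset X.$$
We require that $Y_n$ be closed and that $c_n$ be a positive element of the skew field $K_{Y_n}$ defined below.
\end{definition}

This is not circular. The $n$-th and later rules have no effect on a set whose first coordinates differ by less than $d_n$. So the closedness of $Y_n$ and the skew field $K_{Y_n}$ will depend only on the first $n-1$ rules.

\begin{lemma}\label{closure}
For a finite list of rules, every finite set lies in a finite closed set.
\end{lemma}

\begin{proof}
A point added by a rule lies in a column strictly between the columns of the two points which cause its addition. So the closure meets only finitely many columns. Each added point has the form $i+y$, where $y\in\bigcup Y_n$ and $i$ is a point of the closure in a column further left. By induction from left to right, the closure is finite in each column.
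\end{proof}

\begin{lemma}\label{tower}
Fix a list of rules. To each finite closed set $X$ and each initial segment $I$ of $(X,\prec)$ one can attach a uniform extension $T(X,I)$ with an action of $F_{X\setminus I}$, so that the following holds.

a) The skew field $K(X,I)=T(X,I)(k)$ contains $L$, which is fixed by the action, and positive elements $a_i,s_i$ for $i\in I$. It is generated by $L$ and the orbits of these elements.

b) Let $Y$ be closed, $Y+\gamma\subset X$, and $J=\{j\in Y\mid j+\gamma\in I\}$. There is a unique morphism $T(Y,J)\to T(X,I)$ which fixes $L$, sends $a_j,s_j$ to $a_{j+\gamma},s_{j+\gamma}$ for $j\in J$, and intertwines the actions of $s_j$ and $s_{j+\gamma}$ for $j\in Y\setminus J$.
\end{lemma}

\begin{proof}
Uniqueness in b) follows from a), and it shows that these morphisms are compatible with composition. We use induction on $|I|$, for all $X$ at once. Put $T(X,\emptyset)=T_L$, with the trivial action.

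Let $i=\max I$ and $I'=I\setminus\{i\}$. Let $P$ be the normal closure of $s_i$ in $F_{X\setminus I'}$, ordered as a subgroup of $F$. It is a free group acting on $T(X,I')$, and $F_{X\setminus I'}=P\rtimes F_{X\setminus I}$. Define
\begin{equation}\label{step}
T(X,I)=T(X,I')(P)\langle a_i\rangle.
\end{equation}
For $j\in X\setminus I$ define $f_{ij}\in K(X,I')^+$ as follows. If $j=i+(d_n,0)$, then $i+Y_n\subset I'$, and we let $f_{ij}$ be the image of $c_n$ under the morphism $T(Y_n,Y_n)\to T(X,I')$ given by b) for $\gamma=i$. Otherwise $f_{ij}=1$.

The letter $s_j$ acts on $T(X,I')$, and it acts on the ordered group $P$ by conjugation. Hence it acts on $T(X,I')(P)$. By Theorem \ref{free} b) we extend this automorphism by $a_i\mapsto f_{ij}a_i$. As $F_{X\setminus I}$ is free, this defines an action on $T(X,I)$. Part a) holds because $P$ is generated by the orbit of $s_i$ and now acts by inner automorphisms.

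It remains to construct the morphism in b). If $i-\gamma\notin Y$, take the composite $T(Y,J)\to T(X,I')\subset T(X,I)$. Otherwise $i-\gamma=\max J$; put $J'=J\setminus\{i-\gamma\}$. We extend the morphism $T(Y,J')\to T(X,I')$ through the two steps of \eqref{step}, first by translation of the letters $s_j$ and then by $a_{i-\gamma}\mapsto a_i$. For $j\in Y\setminus J$ it sends $f_{i-\gamma,j}$ to $f_{i,j+\gamma}$, by compatibility with composition. So it intertwines the actions.
\end{proof}

We put $K_X=K(X,X)$. It is a countable ordered skew field, generated by $L$ and the $a_i,s_i$ with $i\in X$. Inside $K_X$, the action of $F_{X\setminus I}$ on $K(X,I)$ is by conjugation. If $Y\subset X$ are closed, then $K_Y\subset K_X$.

We now choose the rules. At step $n$, use Lemma \ref{closure} to find a finite set $X_n$ which contains $X_{n-1}$ (with $X_0=\emptyset$) and $\{-n,\dots,n\}^2$ and is closed for the rules chosen so far. Pick an element of $K_{X_n}^+$. Let $Y_n$ be a translate of $X_n$ lying in the quadrant $p>0$, $q<0$, and let $c_n\in K_{Y_n}$ be the corresponding translate of the element picked. Take $d_n$ larger than the earlier $d_m$ and than all first coordinates in $Y_n$. Then $X_n$ stays closed and $K_{X_n}$ stays unchanged at all later steps. The chain $K_{X_1}\subset K_{X_2}\subset\cdots$ consists of countable skew fields, so by a diagonal enumeration we can arrange that every positive element of its union is picked at some step.

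Let $K$ be this union. Equivalently, $K$ is the direct limit of all the $K_X$. By Lemma \ref{tower} b), $\Z^2$ acts on $K$ by order-preserving automorphisms $\sigma_\gamma$ which fix $L$ and translate the indices of the $a_i$ and $s_i$. For $e\succ0$ put $f_e=c_n$ if $e=(d_n,0)$, and $f_e=1$ otherwise. By construction the $s_i$ commute with $L$, and
\begin{equation}\label{relations}
[s_{i+e},a_i]=\sigma_i(f_e)\qquad(i\in\Z^2,\ e\succ0).
\end{equation}

\begin{proposition}\label{Kplus}
a) Every positive element of $K$ has the form $[s_j,a_i]$.

b) If $0\neq c\in K$ and $\gamma\in\Z^2$ satisfy $ca_{i+\gamma}=a_ic$ for all $i$, then $\gamma=0$ and $c\in k$.
\end{proposition}

\begin{proof}
a) Every positive element is a translate of some $c_n$, so we can use \eqref{relations}.

b) Let $c\in K_X$, and choose $i$ so that $i$ and $i+\gamma$ both exceed all elements of $X$. Let $j$ be the larger of the two. By \eqref{step}, applied to a closed set containing $X\cup\{i,i+\gamma\}$, the element $a_j$ is a free variable over a skew subfield $C$ containing $c$. If $\gamma\ne0$, then $C$ also contains the other one of $a_i,a_{i+\gamma}$, and our equation gives $a_j\in C$, which is absurd. So $\gamma=0$, and $ca_j=a_jc$ in $C*_kk[a_j]$. This forces $c\in k$.
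\end{proof}

Next we show that \eqref{relations} is a complete set of relations. Let $R_0$ be the free product over $k$ of the group ring $L[F]$ and the free algebra on the letters $a_i$, $i\in\Z^2$. Let $\pi:R_0\to K$ be the natural map and put $\Lambda=(R_0)_\pi$. By Theorem \ref{local}, $\Lambda$ is a countable local ring. We denote its maximal ideal by $\m$ and its residue map again by $\pi$. The $a_i$ and $s_i$ are units of $\Lambda$, and the action $\sigma$ lifts to $R_0$ and to $\Lambda$.

For a finite closed set $Y$, let $\Lambda_Y$ be the smallest subring of $\Lambda$ which contains $L$ and the $a_i,s_i$ with $i\in Y$ and is closed under inverting units of $\Lambda$. Then $\pi(\Lambda_Y)=K_Y$. For $e=(d_n,0)$ choose $\tilde f_e\in\Lambda_{Y_n}$ with residue $f_e$, and put $\tilde f_e=1$ for all other $e\succ0$. Define
$$\rho_e=[s_e,a_0]-\tilde f_e\in\m\qquad(e\succ0).$$

\begin{proposition}\label{presentation}
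The ideal $\m$ is generated by the elements $\sigma_i(\rho_e)$.
\end{proposition}

\begin{proof}
Let $\Lambda'$ be the quotient of $\Lambda$ by these elements. It is local, with residue skew field $K$. Fix a finite closed set $X$. By induction on $I$ we construct homomorphisms $\psi:K(X,I)\to\Lambda'$ which lift the inclusion in $K$, are the natural map on $L$ and on the $a_i,s_i$ with $i\in I$, and satisfy
\begin{equation}\label{equivariant}
\psi(s_jcs_j^{-1})=s_j\psi(c)s_j^{-1}\qquad(j\in X\setminus I).
\end{equation}
For $I=\emptyset$ there is nothing to do.

In the notation of \eqref{step}, suppose that $\psi$ is given on $C=K(X,I')$. By \eqref{equivariant} for $I'$, it extends to $C*P$. By Theorem \ref{classical} and Lemma \ref{lift} a), it extends further to $C(P)$, and then to the free skew field on $a_i$ over $C(P)$, which is $K(X,I)$. It suffices to check \eqref{equivariant} on skew field generators. It holds on $C$ and on $P$. For $c=a_i$ and $e=j-i$ it amounts to $\psi(\sigma_i(f_e))=\sigma_i(\tilde f_e)$ in $\Lambda'$. This is trivial unless $e=(d_n,0)$. In that case $i+Y_n\subset I'$, so the skew subfield $\psi(C)$ contains the image of $\sigma_i(\Lambda_{Y_n})$. Thus both sides lie in $\psi(C)$. They have the same residue, so they are equal.

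The union of the skew fields $\psi(K_{X_n})$ is a skew subfield of $\Lambda'$ which contains the image of $R_0$ and maps isomorphically onto $K$. It therefore contains the entries of all the inverse matrices adjoined in forming $\Lambda$. So it is all of $\Lambda'$, and $\Lambda'=K$.
\end{proof}

Finally we show that the relations are independent. Let $B=K*\Z^2=\bigoplus_\gamma Kt^\gamma$ be the skew group ring, in which $t^\gamma ct^{-\gamma}=\sigma_\gamma(c)$. Let $\Omega=B\otimes B$ be the free $B$-bimodule of rank one. By Lemma \ref{lift} b) there is a unique derivation $\partial:\Lambda\to\Omega$, with $\Lambda$ acting through $\pi$, such that
$$\partial(L[F])=0,\qquad\partial a_i=t^ia_0\otimes t^{-i}.$$
Call a family $(\omega_e)$ in $\Omega$ \emph{independent} if the map $\bigoplus_e\Omega\to\Omega$, sending $p\otimes q$ in the summand $e$ to $p\omega_eq$, is injective.

\begin{proposition}\label{independent}
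The family $(\partial\rho_e)_{e\succ0}$ is independent.
\end{proposition}

\begin{proof}
We first show that the elements $\eta_j=s_j\otimes1-1\otimes s_j$ are independent. It suffices to treat $j$ in a finite closed set $X$. Let $E\subset K_X$ be the skew subfield generated by $k$ and $F_X$. It is obtained from $k$ by the successive extensions by the groups $P$ in \eqref{step}. An iterated series field $k((H))((P))$ is the series field of the lexicographically ordered group $H\rtimes P$. Hence $E=k(F_X)$ for a suitable ordering of $F_X$. By Theorem \ref{classical} b) and Lemma \ref{lift} b), for each $l\in X$ there is a derivation $\partial_l:E\to E\otimes E$ with $\partial_ls_l=1\otimes1$ and $\partial_ls_j=0$ for $j\neq l$. The linear map $p\otimes q\mapsto-p\,\partial_lq$ on $E\otimes E$ sends $p\eta_lq$ to $p\otimes q$, and it kills $p\eta_jq$ for $j\neq l$. So the $\eta_j$ freely generate an $E$-subbimodule of $E\otimes E$. Applying the exact functor $B\otimes_E-\otimes_EB$, we see that they are independent in $\Omega$.

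Since $\partial a_0=a_0\otimes1$ and $\partial a_0^{-1}=-1\otimes a_0^{-1}$, we have
$$\partial\rho_e=(s_ea_0s_e^{-1})\,\eta_e\,(s_e^{-1}a_0^{-1})-\partial\tilde f_e.$$
Grade $\Omega$ by the degree of the left tensor factor. The first terms on the right have degree $0$, and they are independent because the factors in parentheses are units. The element $\tilde f_e$ is built from $L$ and from letters with indices $\prec0$, so all components of $\partial\tilde f_e$ have degree $\prec0$. In a non-trivial relation among the $\partial\rho_e$, the components of $\prec$-greatest degree of the coefficients would therefore give a non-trivial relation among the first terms. This is impossible.
\end{proof}

\section{The construction}\label{sec:5}

We can now prove the main result.

\begin{theorem}\label{main}
Let $k$ be a countable ordered field, $G$ an ordered group, and $L$ a countable skew field with $k\subset L\subset k((G))$. There is an ordered skew field $D$ with centre $k$, containing $L$ as an ordered skew subfield, such that the group $D^+$ is generated by four elements $a,s,t_1,t_2$.

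More precisely, $t_1$ and $t_2$ commute, and every element of $D^+$ has the form
$$[u_1su_1^{-1},\,u_2au_2^{-1}]\;[u_3su_3^{-1},\,a]\;u_4\qquad\text{with }u_1,\dots,u_4\in\langle t_1,t_2\rangle.$$
\end{theorem}

The proof is divided into five steps. We keep the notation of Section \ref{sec:4}.

\

{\it 1. A ring of series}

Let $v:\Z^2\to\mathbb R$ be the injective homomorphism $v(p,q)=p+q\sqrt2$. Call a subset of $\Z^2$ \emph{left-finite} if, for each $N$, it has only finitely many elements $\gamma$ with $v(\gamma)\leq N$. For a $\Z^2$-graded ring $H$, let $\widehat H$ be the ring of formal sums of homogeneous elements with left-finite support. A non-zero series has a \emph{leading term}, whose degree $\gamma$ has the least value $v(\gamma)$. We call this value the \emph{order} of the series, and we give $0$ the order $\infty$. Subscripts such as $\geq r$ and $>0$ refer to the order.

Let $R=\Lambda*\Z^2=\bigoplus_\gamma\Lambda t^\gamma$. Call an element of $\widehat R$ \emph{regular} if it is non-zero and its leading coefficient is not in $\m$. By the geometric series, a regular element is invertible. Let $S$ be the smallest subring of $\widehat R$ which contains $R$ and the inverses of its own regular elements. It is countable.

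For any family $g=(g_e)_{e\succ0}$ of elements of $S_{>0}$, let $J(g)$ be the ideal of $S$ generated by the elements $\rho_e-g_e$. By Proposition \ref{presentation}, every $\mu\in\m$ is a finite sum of terms $p\,\sigma_i(\rho_e)\,q$ with $p,q\in\Lambda$. Hence
\begin{equation}\label{rewrite}
\mu\equiv\sum p\,t^ig_et^{-i}\,q\pmod{J(g)}.
\end{equation}
The right-hand side lies in $S_{>0}$, and its support is contained in the union of the supports of the $g_e$.

\

{\it 2. Consistency of the deformed relations}

Let $H=\bigoplus_\gamma H_\gamma$, where $H_\gamma$ consists of the $k$-linear maps $B\to B$ which are homogeneous of degree $\gamma$. This is a graded ring, and we embed $B$ in it by left multiplication. For $\omega=\sum p\otimes q\in\Omega$ and $\delta\in\widehat H$, put $\omega\cdot\delta=\sum p\delta q$.

\begin{lemma}\label{linear}
Given $\gamma\in\Z^2$ and elements $y_e\in H_\gamma$, there is $\delta\in H_\gamma$ such that $\partial\rho_e\cdot\delta=y_e$ for all $e$.
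\end{lemma}

\begin{proof}
Grade $\Omega$ by total degree, so that each $\partial\rho_e$ has degree $0$. By Proposition \ref{independent}, the formula $\Theta(p\,(\partial\rho_e)\,q)=p\,y_e(q)$ defines a left $B$-linear map of degree $\gamma$ from a graded left submodule of $\Omega$ to $B$. Every non-zero homogeneous element of $B$ is invertible, so this submodule has a graded complement. Extend $\Theta$ by zero on the complement and put $\delta(q)=\Theta(1\otimes q)$. Then $(\omega\cdot\delta)(q)=\Theta(\omega q)$ for all $\omega\in\Omega$ and $q\in B$, which gives the claim.
\end{proof}

\begin{lemma}\label{proper}
For every family $g$ we have $J(g)\neq S$.
\end{lemma}

\begin{proof}
If $1\in J(g)$, then $1$ lies in the ideal generated by the $\rho_e-g_e$ with $e$ in some finite set $\mathcal E$. So it suffices to find a homomorphism $\widehat R\to\widehat H$ killing these elements. Choose $\varepsilon>0$ with $g_e\in\widehat R_{\geq\varepsilon}$ for $e\in\mathcal E$.

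Let $\alpha\in a_0+\widehat H_{\geq\varepsilon}$. Map $R_0$ to $\widehat H_{\geq0}$ by $\pi$ on $L[F]$ and by $a_i\mapsto t^i\alpha t^{-i}$. This map is congruent to $\pi$ modulo $\widehat H_{\geq\varepsilon}$, so by the geometric series it inverts every matrix that $\pi$ inverts. It therefore extends to $\varphi_\alpha:\Lambda\to\widehat H_{\geq0}$. The identity $\varphi_\alpha(\sigma_\gamma(\lambda))=t^\gamma\varphi_\alpha(\lambda)t^{-\gamma}$ holds on $R_0$, hence on $\Lambda$. Thus we obtain a homomorphism
$$\varphi_\alpha:\widehat R\to\widehat H,\qquad\sum\lambda_\gamma t^\gamma\mapsto\sum\varphi_\alpha(\lambda_\gamma)t^\gamma.$$

Let $r\geq\varepsilon$, $\delta\in\widehat H_{\geq r}$ and $\alpha'=\alpha+a_0\delta$. The maps $\varphi_{\alpha'}$ and $\varphi_\alpha$ agree modulo $\widehat H_{\geq r}$ on $R_0$, hence on $\Lambda$. In particular $\varphi_{\alpha'}(g_e)\equiv\varphi_\alpha(g_e)$ modulo $\widehat H_{\geq r+\varepsilon}$ for $e\in\mathcal E$. Both maps are congruent to $\pi$ modulo $\widehat H_{\geq\varepsilon}$ on $\Lambda$. So their difference induces a derivation from $\Lambda$ to the $K$-bimodule $\widehat H_{\geq r}/\widehat H_{\geq r+\varepsilon}$. It agrees with the derivation $\lambda\mapsto\partial\lambda\cdot\delta$ on $L[F]$ and on the $a_i$, hence everywhere by Lemma \ref{lift} b). Altogether, for $e\in\mathcal E$,
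\begin{equation}\label{newton}
\varphi_{\alpha'}(\rho_e-g_e)\equiv\varphi_\alpha(\rho_e-g_e)+\partial\rho_e\cdot\delta\pmod{\widehat H_{\geq r+\varepsilon}}.
\end{equation}

We now construct elements $\alpha_n$ with $\varphi_{\alpha_n}(\rho_e-g_e)\in\widehat H_{\geq n\varepsilon}$ for $e\in\mathcal E$. We can take $\alpha_1=a_0$, as $\pi(\rho_e)=0$. Given $\alpha_n$, these finitely many errors have only finitely many terms of order less than $(n+1)\varepsilon$. Applying Lemma \ref{linear} in each of the degrees which occur, we find $\delta\in\widehat H_{\geq n\varepsilon}$ such that $\partial\rho_e\cdot\delta$ cancels these terms for every $e\in\mathcal E$. By \eqref{newton} we can take $\alpha_{n+1}=\alpha_n+a_0\delta$. The $\alpha_n$ converge to an element $\alpha$, and $\varphi_\alpha(\rho_e-g_e)=0$ for all $e\in\mathcal E$.
\end{proof}

\

{\it 3. Choice of the relations}

\begin{lemma}\label{choice}
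There is a family $g$ with the following two properties.

a) For every $h\in S_{>0}$ there is $e\succ0$ with $[s_e,a_0]\equiv1+h$ modulo $J(g)$.

b) For every $z\in S$ and $N\in\mathbb N$, the element $z$ is congruent modulo $J(g)$ to a regular element of $S$ or to an element of $S_{\geq N}$.
\end{lemma}

\begin{proof}
We first note that b) holds whenever only finitely many $g_e$ are non-zero. Let $\Gamma\subset\Z^2$ be the monoid generated by their supports. These supports are left-finite and $v$ is positive on them, so $\operatorname{supp}(z)+\Gamma$ is left-finite. If $z$ is neither zero nor regular, its leading term is $\mu t^\gamma$ with $\mu\in\m$, and we replace $\mu$ according to \eqref{rewrite}. This increases the order, and the support stays within the original set $\operatorname{supp}(z)+\Gamma$. After finitely many replacements we reach a regular element or one of order at least $N$.

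Now enumerate $S_{>0}$ as $h_1,h_2,\dots$ and $S\times\mathbb N$ as $(z_1,N_1),(z_2,N_2),\dots$. We assign values to the $g_e$ in steps, finitely many at each step. At step $n$, choose an unassigned index $e$ with $\tilde f_e=1$ (there are infinitely many) and assign $g_e=h_n$. This secures a) for $h_n$. Next, regard the unassigned $g_e$ as zero and apply the preceding paragraph to $(z_n,N_n)$. The resulting congruence uses only finitely many of the generators $\rho_e-g_e$. Assign the value $0$ to those of the corresponding $g_e$ which are still unassigned. The congruence then holds whatever values are assigned later. At the end, put $g_e=0$ for the indices which were never assigned.
\end{proof}

\

{\it 4. The ordered skew field}

Fix $g$ as in Lemma \ref{choice} and put
$$\bar J=\bigcap_{N\in\mathbb N}\bigl(J(g)+S_{\geq N}\bigr),\qquad D=S/\bar J.$$
Here $\bar J$ is an ideal, since multiplication by a fixed element lowers orders by a bounded amount. If $1\in\bar J$, then $J(g)$ contains an element $1-h$ with $h\in S_{\geq1}$. This is a unit of $S$, contrary to Lemma \ref{proper}. So $D\neq0$. By Lemma \ref{choice} b), every non-zero element of $D$ is the image of a regular element. Thus $D$ is a skew field.

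Call a regular element of $S$ \emph{positive} if the residue of its leading coefficient is positive in $K$. Sums of positive elements are positive. So are products, because the $\sigma_\gamma$ preserve the order of $K$. Let $D^+$ be the set of images of positive elements. It does not contain $0$, as regular elements are units, and $D=D^+\cup\{0\}\cup-D^+$. Hence $D$ is an ordered skew field. The map $L\to D$ sends $L^+$ to $D^+$, so it is an embedding of ordered skew fields.

\

{\it 5. The generators and the centre}

Let $a,s,t_1,t_2\in D^+$ be the images of $a_0,s_0,t^{(1,0)},t^{(0,1)}$. Take a positive $z\in S$, with leading term $\lambda t^\gamma$. By Proposition \ref{Kplus} a), there is a commutator $w=[s_j,a_i]\in\Lambda$ with $\pi(w)=\pi(\lambda)$. Then
$$w^{-1}zt^{-\gamma}\in1+\m+S_{>0}.$$
By \eqref{rewrite} this element is congruent to $1+h$ for some $h\in S_{>0}$, and by Lemma \ref{choice} a) it is congruent to some $[s_e,a_0]$. Therefore
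$$z\equiv[s_j,a_i]\,[s_e,a_0]\,t^\gamma\pmod{\bar J}.$$
Since $s_j=t^js_0t^{-j}$ and $a_i=t^ia_0t^{-i}$, this is the form stated in the theorem.

It remains to find the centre, which certainly contains $k$. For a regular element with leading term $\lambda t^\gamma$, the element $\pi(\lambda)t^\gamma\in B$ depends only on its image in $D$. Indeed, if two regular elements give different results, then their difference is regular, and so it is non-zero in $D$. We obtain a homomorphism $\ell$ from $D\setminus\{0\}$ onto the group of non-zero homogeneous elements of $B$.

Let $z\neq0$ be central in $D$. Then $\ell(z)$ commutes with all the $a_i$, so $\ell(z)=c\in k$ by Proposition \ref{Kplus} b). Suppose that $z\neq c$. The same argument gives $\ell(z-c)\in k$, so $z-c$ is the image of a regular element of order $0$. By \eqref{rewrite}, it is also the image of an element of $S_{>0}$. The difference of these two elements is regular and lies in $\bar J$, a contradiction. Hence $z\in k$, and Theorem \ref{main} is proved.
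\hfill\qed

\

Let us record what this means for semirings.

\begin{corollary}\label{cor}
a) There are $2^{\aleph_0}$ pairwise non-isomorphic additively cancellative parasemifields which are generated by five elements as multiplicative semigroups, and hence as semirings.

b) For every countable ordered field $k$ and every countable ordered group $G$, one such parasemifield contains both the semiring $k^+$ and the group $G$.

c) Both assertions of Theorem \ref{KK} fail for non-commutative semirings.
\end{corollary}

\begin{proof}
The semigroup $D^+$ is generated by $a,s,t_1,t_2$ and $(ast_1t_2)^{-1}$. The centre of $D^+$ is the semiring $k^+$, which determines $k$. The fields generated by the square roots of the primes in a given set are pairwise non-isomorphic, and this proves a). For b), take $L=k(G)$. For c), note that a parasemifield has no proper ideals, and that $D^+$ is not a ring and is neither additively idempotent nor additively constant.
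\end{proof}

The proof of Theorem \ref{main} applies to any countable ordered skew field of the form $L=T(k)$, where $T$ is a uniform extension. We do not know whether every countable ordered skew field embeds in one with a finitely generated positive cone, nor whether two generators suffice.

\end{document}
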